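\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{{\bf Remark}}
\newtheorem*{definition}{{\bf Definition}}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Recognizing bi-Lipschitz subsets of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A doubling metric space embeds bi-Lipschitzly into some Euclidean space if and only if the almost geodesics between any two points spend a fixed fraction of their length on a uniformly embeddable set. We use this criterion to show that embeddability can be recognized in quasi-polynomial time. If an $n$-point metric space embeds into $\R^N$ with distortion $D$, then an embedding into $\R^{N'}$ with distortion $D'$ can be found in time $\exp((\log n)^{O(N)})$, where $N'$ and $D'$ depend only on $N$ and $D$. With $N'=N\ge3$ this problem is known to be NP-hard.
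\end{abstract}

\maketitle

\section{Introduction}

A map $f$ from a metric space $(X,d)$ into a normed space has distortion at most $D$ if, after rescaling $f$,
\[
\frac1D\,d(x,y)\le \|f(x)-f(y)\|\le d(x,y)\qquad\text{for all }x,y\in X.
\]
We call $X$ \emph{embeddable} if it has a map of finite distortion into some $\R^N$. The bi-Lipschitz embedding problem asks how to recognize embeddable spaces; see \cite[Chapter 12]{Heinonen} and \cite[Section 3]{Naor}.

An embeddable space is doubling. Assouad \cite{Assouad} proved that this condition is sufficient for snowflakes. It is not sufficient in general, as the Heisenberg group \cite{Pansu,Semmes96} and the Laakso spaces \cite{Laakso,Cheeger} show. These examples do not embed even into Hilbert space. Lang and Plaut \cite{LP} asked whether doubling and embeddability into Hilbert space together suffice, and for a long time this was the natural candidate for an answer. A counterexample appeared in September 2026 \cite{OpenAI}.

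On the positive side, Seo \cite{Seo1} embedded the Grushin plane by joining an embedding of the singular line to embeddings of the Whitney boxes in its complement. She turned this into a general criterion \cite{Seo2}: a doubling space is embeddable if a closed subset is embeddable and the Whitney cubes of its complement are uniformly so. Romney \cite{Romney} removed a uniform perfectness hypothesis from this criterion, and Zolotov \cite{Zolotov} used a related extension theorem for Alexandrov spaces. Each application of the criterion increases the dimension, so it can be iterated only finitely often.

A space embeds into $\R^N$ with distortion $D$ exactly when its finite subsets do. The embedding problem therefore has a precise finite form: is there an efficient test that accepts the spaces which embed with parameters $(N,D)$, and accepts only spaces which embed with some parameters $(N',D')$? Here $N'$ and $D'$ must not depend on the number of points. A positive answer to the question of Lang and Plaut would have given such a test, since Hilbert distortion is computed by semidefinite programming \cite{LLR}. If the dimension is not allowed to grow, there is a strong negative result of Matou\v sek and Sidiropoulos \cite{MS}. For each $N\ge3$ it is NP-hard to distinguish $n$-point spaces that embed into $\R^N$ with constant distortion from those that need distortion $n^{c/N}$.

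In this paper we give such a test, running in quasi-polynomial time. It rests on a way to iterate Seo's construction infinitely often in bounded dimension. A \emph{chain} from $x$ to $y$ is a sequence $x=x_0,\dots,x_m=y$ in which consecutive points are distinct. Its \emph{steps} are the pairs $e=(x_{i-1},x_i)$, and its length is the sum of the numbers $|e|=d(x_{i-1},x_i)$.

\begin{definition}
Let $\eps>0$. A step $e=(z,z')$ is \emph{$\eps$-close} to a set $A\subset X$ if $\eps\dist(z,A)\le |e|$. The set $A$ is an \emph{$\eps$-gate} for two distinct points $x,y$ if, in every chain from $x$ to $y$ of length at most $(1+\eps)d(x,y)$, the steps that are $\eps$-close to $A$ have total length at least $\eps\,d(x,y)$.
\end{definition}

\begin{theorem}\label{T1}
A metric space $X$ is embeddable if and only if it is doubling and there are $N$, $D$ and $\eps>0$ such that any two distinct points have an $\eps$-gate that embeds into $\R^N$ with distortion $D$. The dimension and distortion of the embedding of $X$ depend only on $N$, $D$, $\eps$ and the doubling constant.
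\end{theorem}

Gates can be very small. In a snowflake, every almost geodesic chain has a long step, so $\{x\}$ is a gate and we recover Assouad's theorem. In a geodesic tree the segment $[x,y]$ is a gate, and we recover the embeddability of doubling trees \cite{GKL}. The Grushin plane and other examples are treated in Section 5.

In Hilbert space we can always find gates that are almost ultrametric. Following \cite{DS}, call a space \emph{$T$-disconnected} if, for every $s>0$, each chain with steps of length at most $s$ has diameter at most $Ts$. Such a space is $T$-bi-Lipschitz to an ultrametric space.

\begin{theorem}\label{T2}
For every $K$ there is $C$ with the following property. Let $X$ be a $K$-doubling subset of Hilbert space with $n\ge2$ points. If every $(C\log n)$-disconnected subset of $X$ embeds into $\R^N$ with distortion $D$, then $X$ embeds into $\R^{N'}$ with distortion $D'$, where $N'$ and $D'$ depend only on $K$, $N$ and $D$.
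\end{theorem}

These subsets can be examined by dynamic programming, which gives our main result.

\begin{theorem}\label{T3}
For all $N$ and $D$ there are $N'$, $D'$ and a deterministic algorithm with the following property. Given an $n$-point metric space $X$, it runs in time
\[
\exp\big(O((\log n)^{2N}\log\log n)\big),
\]
and either returns an embedding of $X$ into $\R^{N'}$ with distortion at most $D'$, or correctly reports that $X$ does not embed into $\R^N$ with distortion $D$.
\end{theorem}

Here time counts operations on real numbers. In addition the algorithm solves one semidefinite program approximately, which takes time polynomial in the size of the input. By \cite{MS}, one cannot take $N'=N$ in Theorem \ref{T3} unless every problem in NP has a quasi-polynomial algorithm.

Several ingredients come from earlier work. The coloring of Whitney balls is taken from \cite{Seo1,Seo2}. Discounting the steps of a chain is close to the argument of Tyson and Wu \cite{TW} for snowflakes, and to the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. Dynamic programming over a hierarchy with polylogarithmic interfaces goes back to Arora \cite{Arora} and Talwar \cite{Talwar}, and embeddings of ultrametrics were studied algorithmically in \cite{BCIS}. The new points are Lemma \ref{cost}, which lets us reuse coordinates, and the walls of Lemma \ref{walls}, which every almost geodesic crosses transversally.

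\section{Preliminaries}
We fix notation and record two standard constructions.

\noindent{\bf Notation}. Balls $B(x,r)$ are closed. A space is $K$-doubling if each ball is covered by $K$ balls of half the radius. We write $t_+=\max(t,0)$. The symbol $\|\cdot\|$ denotes the maximum norm on $\R^N$, and $\ell_\infty^N=(\R^N,\|\cdot\|)$. Passing between this norm and the Euclidean norm changes distortion by a factor of at most $\sqrt N$.

\noindent{\bf Charts}. An embedding of a subset gives a map on the whole space which separates points near the subset from all other points.

\begin{lemma}\label{chart}
Suppose that $\emptyset\ne A\subset X$ embeds into $\ell_\infty^N$ with distortion $L$, and put $b=1/(7L)$. There is a $1$-Lipschitz map $u:X\to\ell_\infty^{N+1}$ such that
\[
\|u(x)-u(y)\|\ge b\,d(x,y)\qquad\text{whenever }\dist(x,A)<b\,d(x,y).
\]
\end{lemma}

\begin{proof}
Extend the embedding to a $1$-Lipschitz map $f$ on $X$, applying McShane's formula to each coordinate, and put $u=(f,\dist(\cdot,A))$. Let $t=d(x,y)$. If the last coordinates of $u(x)$ and $u(y)$ differ by less than $bt$, there are $a,a'\in A$ with $d(x,a)<bt$ and $d(y,a')<2bt$. Then $\|f(x)-f(y)\|\ge(1-3b)t/L-3bt\ge bt$.
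\end{proof}

We call $u$ a \emph{chart} for $A$. Taking products of charts shows that a finite union of embeddable sets is embeddable, quantitatively; this was proved in \cite{LP}.

\noindent{\bf Whitney nets}. We use nets in place of Whitney cubes.

\begin{lemma}\label{net}
Let $X$ be $K$-doubling, let $\rho:X\to[0,\infty)$ be $1$-Lipschitz, and let $0<\sigma<1$. There is a countable set $P\subset\{\rho>0\}$ with the following properties.
\begin{enumerate}
\item If $\rho(x)>0$, then $d(x,p)<\sigma\rho(x)$ for some $p\in P$.
\item For $p\in P$ and $\Lambda\ge1$, at most $C(K,\sigma,\Lambda)$ points $q\in P$ satisfy $d(p,q)\le\Lambda\min(\rho(p),\rho(q))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $P$ maximal subject to $d(p,q)\ge\sigma\min(\rho(p),\rho(q))$ for $p\ne q$. Maximality gives (1). The points in (2) have $\rho(q)\ge\rho(p)/(1+\Lambda)$. They are therefore $\sigma\rho(p)/(1+\Lambda)$-separated, and they lie in $B(p,\Lambda\rho(p))$. Countability follows from the separability of $X$.
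\end{proof}

\section{Proof of Theorem \ref{T1}}
If $X$ is embeddable, then it is doubling and $X$ itself is a gate for every pair, with $\eps=1/2$. We prove the converse in three parts. First we exhaust $X$ by an increasing sequence of unions of gates, and attach a map $G_k$ to each stage. Next we show that distances survive when the steps belonging to later stages are discounted. Finally we use the discounted distances to make $G_k$ nearly constant at later stages, so that infinitely many stages can share the same coordinates.

Let $X$ be $K$-doubling. Assume that each pair $x\ne y$ has an $\eps$-gate $A(x,y)$ which embeds into $\ell_\infty^N$ with distortion $L$. We may decrease $\eps$, so assume $\eps\le1/2$. Put
\[
b=\frac1{7L},\qquad \eta=\frac{b\eps}{2000},\qquad \sigma=\frac{\eps\eta}{20},\qquad \theta=\frac1{1+\eps/4},\qquad \kappa=\frac{\eps}{16}.
\]

\subsection{An exhaustion by gates}
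We define sets $A_0\subset A_1\subset\cdots$ and write $\rho_k=\dist(\cdot,A_k)$. Let $A_0$ be a single point. Given $A_k$, let $P_k$ be the net of Lemma \ref{net} for $\rho_k$ and $\sigma$. Let $I_k$ be the set of pairs $\alpha=(p,q)\in P_k\times P_k$ with $d(p,q)\le3\eta\rho_k(p)$. For such a pair put $R=\rho_k(p)$ and
\[
A_\alpha=\begin{cases}\{p\},&p=q,\\ A(p,q)\cap B(p,R/10),&p\ne q.\end{cases}
\]
If $p\ne q$, then $A_\alpha$ is still an $\eps$-gate for $p,q$. Indeed, in a chain from $p$ to $q$ of length at most $2d(p,q)$, every step $e=(z,z')$ satisfies
\[
d(p,z)+|e|/\eps\le12\eta R/\eps<R/10.
\]
Set $A_{k+1}=A_k\cup\bigcup_{\alpha\in I_k}A_\alpha$. Since $P_k\subset A_{k+1}$,
\begin{equation}\label{decay}
\rho_{k+1}\le\sigma\rho_k .
\end{equation}

\begin{definition}
The \emph{generation} $g(e)$ of a pair $e=(x,y)$ of distinct points is the least $k\ge0$ with $\min(\rho_k(x),\rho_k(y))<b|e|$.
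\end{definition}

It is finite by \eqref{decay}. Since $6\sigma/\eps<b$, the same inequality gives
\begin{equation}\label{gen}
g(e)\le j+1\quad\text{if an endpoint $z$ of $e$ has }\rho_j(z)\le6|e|/\eps .
\end{equation}

\begin{lemma}\label{stage}
There are an integer $M=M(K,N,L,\eps)$ and $1$-Lipschitz maps $G_k:X\to\ell_\infty^M$, $k\ge0$, whose coordinates lie between $0$ and $\rho_k$, such that
\[
\|G_k(x)-G_k(y)\|\ge\frac b{200}\,d(x,y)\qquad\text{whenever }g(x,y)=k+1.
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_k$. For $\alpha=(p,q)\in I_k$, let $R=\rho(p)$ and let $u_\alpha$ be a chart for $A_\alpha$. Define
\begin{align*}
v^0_\alpha(x)&=(R/2-d(x,p))_+,\\
v^i_\alpha(x)&=\min\big\{(u^i_\alpha(x)-u^i_\alpha(p)+R/4)_+,\ v_\alpha^0(x)\big\},\qquad1\le i\le N+1.
\end{align*}
These functions are $1$-Lipschitz, lie between $0$ and $\rho$, and vanish outside $B(p,R/2)$. On $B(p,R/8)$ the function $v^i_\alpha$ differs from $u^i_\alpha$ by a constant, for $i\ge1$.

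Say that distinct pairs $(p,q),(p',q')\in I_k$ \emph{conflict} if
\[
d(p,p')\le(300/b)\min(\rho(p),\rho(p')).
\]
By Lemma \ref{net}, each pair has boundedly many conflicts. Color $I_k$ with boundedly many colors so that conflicting pairs have different colors. The balls $B(p,\rho(p)/2)$ belonging to one color are disjoint. For each color and each $0\le i\le N+1$, let $G_k$ have the coordinate $\sup_\alpha v^i_\alpha$, where $\alpha$ runs over that color and an empty supremum is $0$. These coordinates are $1$-Lipschitz and lie between $0$ and $\rho$.

Let $g(x,y)=k+1$ and $t=d(x,y)$. Then $\rho(x),\rho(y)\ge bt$, and we may assume $\rho_{k+1}(x)<bt$. Hence $\dist(x,A_\alpha)<bt$ for some $\alpha=(p,q)\in I_k$.

Suppose first that $t\le\rho(x)/100$. With $R=\rho(p)$ we have $\rho(x)\le R+R/10+t$, so $t\le R/90$. Thus $x,y\in B(p,R/8)$, and Lemma \ref{chart} gives $\|G_k(x)-G_k(y)\|\ge bt$.

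Suppose now that $t>\rho(x)/100$. Choose instead $p\in P_k$ with $d(x,p)<\sigma\rho(x)$, and let $\alpha=(p,p)$. Then
\[
v^0_\alpha(x)-v^0_\alpha(y)\ge\min\{\rho(p)/2-\sigma\rho(x),\ t-2\sigma\rho(x)\}\ge\frac{\rho(x)}{200}\ge\frac{bt}{200}.
\]
It remains to check that no other pair $(p',q')$ of the same color has $y\in B(p',\rho(p')/2)$. For such a pair, $\frac23\rho(y)\le\rho(p')\le2\rho(y)$. Since $bt\le\rho(y)\le101t$, we get $d(p,p')\le103t$ and $\min(\rho(p),\rho(p'))\ge bt/2$. The two pairs would conflict.
\end{proof}

\subsection{Discounted distances}
For a chain $\gamma$, define
\[
\ell_k(\gamma)=\sum_{e\in\gamma}\theta^{(g(e)-k)_+}|e| .
\]
Note that $\ell_k\ge\theta\ell_{k+1}$. Let $d_k(x,y)$ be the infimum of $\ell_k$ over all chains from $x$ to $y$, with $d_k(x,x)=0$. This is a pseudometric.

Call a chain $x_0,\dots,x_m$ a \emph{$k$-piece} if $x_m$ is its first point outside $B(x_0,\eta\rho_k(x_0))$. Every chain splits into consecutive $k$-pieces and a remainder, possibly a single point. The remainder lies in $B(z,\eta\rho_k(z))$, where $z$ is its first point.

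\begin{lemma}\label{cost}
Every $k$-piece $\gamma$ from $x$ to $y$ satisfies $\ell_k(\gamma)\ge\kappa\,d(x,y)$. Consequently,
\begin{equation}\label{coarse}
d(x,y)\le\kappa^{-1}d_k(x,y)+2\eta\rho_k(y)\qquad\text{for all }x,y\in X.
\end{equation}
\end{lemma}

\begin{proof}
We argue for all $k$ at once, by induction on $\max_{e\in\gamma}(g(e)-k)_+$. If this number is $0$, then $\ell_k(\gamma)$ is the length of $\gamma$ and the assertion holds. Otherwise we may assume the assertion for all $(k+1)$-pieces contained in $\gamma$.

Put $r=\eta\rho_k(x)$ and $\Delta=d(x,y)>r$. By \eqref{decay},
\begin{equation}\label{small}
\rho_{k+1}\le\sigma\rho_k\le\eps r/10\qquad\text{on }B(x,2r).
\end{equation}
Let $e$ be the last step of $\gamma$. If $|e|\ge r$, then $\Delta\le2|e|$. Also $g(e)\le k+2$, by \eqref{gen} and \eqref{small}. Hence $\ell_k(\gamma)\ge\theta^2\Delta/2\ge\kappa\Delta$.

Now let $|e|<r$. Then $r<\Delta<2r$ and $\gamma\subset B(x,2r)$. Split $\gamma$ into $(k+1)$-pieces with endpoints $x=z_0,z_1,\dots,z_s$ and a remainder. By \eqref{small}, $d(z_s,y)\le\eps r/10$. Put $t_i=d(z_{i-1},z_i)$ and $S=\sum t_i$.

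If $S\ge(1+\eps/4)\Delta$, the induction hypothesis gives
\[
\ell_k(\gamma)\ge\theta\ell_{k+1}(\gamma)\ge\theta\kappa S\ge\kappa\Delta .
\]

If $S<(1+\eps/4)\Delta$, we use a gate. By Lemma \ref{net} and \eqref{small}, there are $p,q\in P_k$ within $\eps r/10$ of $x$ and $y$ respectively. Then
\[
(1-\eps/5)\Delta\le d(p,q)\le2.1\,r\le3\eta\rho_k(p),
\]
so $\alpha=(p,q)\in I_k$ and $p\ne q$. Consider the chain $p,z_0,\dots,z_s,q$, omitting an end step if it has length zero. Its two end steps have total length at most $0.3\,\eps\Delta$. Its length is therefore at most $(1+0.55\,\eps)\Delta\le(1+\eps)d(p,q)$. The steps that are $\eps$-close to $A_\alpha$ have total length at least $\eps\,d(p,q)\ge0.9\,\eps\Delta$. Since $A_\alpha\subset A_{k+1}$, the set $E=\{i:\rho_{k+1}(z_{i-1})\le t_i/\eps\}$ satisfies
\[
\sum_{i\in E}t_i\ge\eps\Delta/2 .
\]
For $i\in E$, let $e_i$ be the last step of the piece from $z_{i-1}$ to $z_i$. It is a step of $\gamma$, and
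\[
|e_i|\ge t_i-\eta\rho_{k+1}(z_{i-1})\ge t_i/2,\qquad \rho_{k+1}(z_i)\le t_i/\eps+t_i\le4|e_i|/\eps .
\]
By \eqref{gen}, $g(e_i)\le k+2$. Hence $\ell_k(\gamma)\ge\theta^2\eps\Delta/4\ge\kappa\Delta$, which completes the induction.

Finally, split an arbitrary chain from $x$ to $y$ into $k$-pieces and a remainder starting at $z$. Its $\ell_k$-length is at least $\kappa\,d(x,z)$. Moreover $d(z,y)\le\eta\rho_k(z)\le\eta\rho_k(y)+\eta\,d(z,y)$, so $d(z,y)\le2\eta\rho_k(y)$. This proves \eqref{coarse}.
\end{proof}

\subsection{The global embedding}
Define $H_k:X\to\ell_\infty^M$, one coordinate at a time, by
\[
H_k^i(x)=\inf_{y\in X}\big\{G^i_k(y)+2\eta\rho_{k+1}(y)+\kappa^{-1}d_{k+1}(x,y)\big\}.
\]
Since $G_k$ is $1$-Lipschitz, \eqref{coarse} gives $H_k^i\ge G_k^i$. Taking $y=x$ gives an upper bound, so
\begin{equation}\label{close}
0\le G^i_k\le H^i_k\le G^i_k+2\eta\rho_{k+1}\le2\rho_k .
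\end{equation}

Fix $x\ne y$, and write $t=d(x,y)$ and $g=g(x,y)$. Then $\rho_g(x),\rho_g(y)\le2t$. We claim that
\begin{equation}\label{both}
\|H_k(x)-H_k(y)\|\le\kappa^{-1}\theta^{|k+1-g|}\,t\qquad\text{for all }k\ge0.
\end{equation}
For $k<g$, note that $H_k$ is $\kappa^{-1}$-Lipschitz for $d_{k+1}$, and that the chain with one step gives $d_{k+1}(x,y)\le\theta^{g-k-1}t$. For $k\ge g$, \eqref{decay} and \eqref{close} bound the left side of \eqref{both} by $4\sigma^{k-g}t$. This suffices because $\sigma\le\theta$ and $4\le\theta/\kappa$.

If $g\ge1$, then Lemma \ref{stage} and \eqref{close} also give
\begin{equation}\label{lower}
\|H_{g-1}(x)-H_{g-1}(y)\|\ge\Big(\frac b{200}-4\eta\Big)t\ge\frac b{400}\,t .
\end{equation}

Choose $m$ so that $2\kappa^{-1}\theta^m/(1-\theta^m)\le b/800$, and put
\[
F=(\rho_0,F_0,\dots,F_{m-1}),\qquad F_j=\sum_{k\equiv j\ (\mathrm{mod}\ m)}H_k .
\]
The series converge by \eqref{decay} and \eqref{close}. By \eqref{both}, $F$ is Lipschitz with constant $2\kappa^{-1}/(1-\theta)$. If $g=0$, then $|\rho_0(x)-\rho_0(y)|\ge(1-2b)t$, because $A_0$ is a point. If $g\ge1$, take $j\equiv g-1\pmod m$. Then \eqref{both} and \eqref{lower} give $\|F_j(x)-F_j(y)\|\ge bt/800$. Thus $F$ is a bi-Lipschitz embedding into $\ell_\infty^{1+mM}$, and all constants depend only on $K$, $N$, $L$ and $\eps$. \qed

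\begin{remark}
If $X$ has $n$ points and the gates are given with their embeddings, then $F$ can be computed in time polynomial in $n$. The sets $A_k$ increase strictly until they fill $X$, so there are at most $n$ stages. Each stage uses a greedy net, a greedy coloring, a shortest path computation, and minima over $X$.
\end{remark}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}
We first construct disconnected gates in Hilbert space. We then show how to embed them.

\subsection{Gates in Hilbert space}
A set becomes disconnected if we cut it along thin spherical shells at every scale. The danger is that an almost geodesic may run inside a shell. We avoid this by using a norm whose spheres are transversal to the segment from $x$ to $y$.

\begin{lemma}\label{walls}
Let $X$ be a $K$-doubling subset of a Hilbert space $\mathcal H$ with $n\ge2$ points, and let $\eps=1/4000$. Any two distinct points $x,y\in X$ have an $\eps$-gate $A$ that is $(C(K)\log n)$-disconnected. The ratio of any two nonzero distances in $A$ is at most $80n$, and $A$ can be computed in polynomial time.
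\end{lemma}

\begin{proof}
Write $|\cdot|$ for the norm of $\mathcal H$, and rescale so that $u=y-x$ has $|u|=1$. Define a second norm by
\[
|v|_u=|\langle v,u\rangle|+\tfrac12|v|,\qquad\text{so that}\quad\tfrac12|v|\le|v|_u\le\tfrac32|v| .
\]
Put $s_j=2^{-j}$, $J=\lceil\log_2(10n)\rceil$ and $\delta=1/(600K^5(J+1))$. Let $Z_0\subset\dots\subset Z_J$, where $Z_j$ is a maximal $s_j$-separated subset of $X\cap B(x,2)$. For $a\in Z_J$, let $s(a)$ be the largest $s_j$ with $a\in Z_j$. For $z\in Z_i$, define the \emph{wall}
\[
W(z,i)=\big\{v\in\mathcal H:\ \big|\,|v-z|_u-2s_i\big|\le\delta s_i\big\}.
\]
Let $W^*(z,i)$ be the same set with $2\delta$ in place of $\delta$. Discard a point $a\in Z_J$ if it lies in a wall $W(z,i)$ with $\delta s_i\ge10s(a)$. Let $A$ consist of the remaining points. Nonzero distances in $A$ lie between $s_J\ge1/(20n)$ and $4$.

\emph{The set $A$ is $(400/\delta)$-disconnected.} Consider a chain in $A$ with steps at most $s$. If $s<s_J$, it is a single point. If $s\ge\delta/40$, its diameter is at most $4\le400s/\delta$. Otherwise there is $0\le i\le J$ with $\delta s_i/40\le s<\delta s_i/20$.

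Choose $z\in Z_i$ within $s_i$ of the first point of the chain. The function $|\cdot-z|_u$ starts below $(2-\delta)s_i$ and changes by less than $\delta s_i/10$ at each step. If it ever exceeded $(2+\delta)s_i$, two consecutive points $a,a'$ would lie in $W(z,i)$. Neither was discarded, so
\[
|a-a'|\ge\min(s(a),s(a'))>\delta s_i/10>s,
\]
a contradiction. Hence the chain stays within $5s_i$ of $z$, and its diameter is at most $10s_i\le400s/\delta$.

\emph{The set $A$ is a gate.} Take a chain from $x$ to $y$ of length $\ell\le1+\eps$. Deleting loops only removes steps, so we may assume that it has fewer than $n$ steps. Let $\gamma:[0,\ell]\to\mathcal H$ be the corresponding polygon, with unit speed. Then
\[
\int_0^\ell|\gamma'-u|^2=2\ell-2\le2\eps .
\]
Let $E$ be the set of $\tau\in[0,\ell]$ such that $|\gamma'-u|^2$ has average at most $1/100$ on every interval containing $\tau$. By the maximal inequality on the line, the complement of $E$ has measure at most $400\eps=1/10$. For $\tau<\tau'$ in $E$, the Cauchy--Schwarz inequality gives
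\[
\langle\gamma(\tau')-\gamma(\tau),u\rangle\ge0.9\,(\tau'-\tau).
\]

Fix $z\in Z_i$, and split $E$ into two parts according to the sign of $\langle\gamma(\tau)-z,u\rangle$. If $\tau<\tau'$ lie in the same part, then
\[
\big|\,|\gamma(\tau')-z|_u-|\gamma(\tau)-z|_u\big|\ge(0.9-0.5)(\tau'-\tau).
\]
Therefore the set of $\tau\in E$ with $\gamma(\tau)\in W^*(z,i)$ is covered by two intervals of length $10\delta s_i$.

If $\gamma$ meets $W^*(z,i)$, then $z$ is within $6s_i$ of $\gamma$. Divide $\gamma$ into at most $3/s_i$ arcs of length at most $s_i$. At most $K^5$ points of $Z_i$ lie within $6s_i$ of any one arc. Summing over $z$ and $i$, the set of $\tau\in E$ for which $\gamma(\tau)$ lies in some $W^*(z,i)$ has measure at most $60K^5\delta(J+1)=1/10$. Also, the steps shorter than $s_J$ have total length at most $1/10$.

Thus there is a set of measure at least $7/10$ of parameters $\tau$ such that $\gamma(\tau)$ avoids every $W^*(z,i)$ and lies on a step $e=(w,w')$ with $|e|\ge s_J$. For such a step, choose $0\le j\le J$ with $s_j\le|e|<2s_j$, and choose $a\in Z_j$ with $|a-w|<s_j$. Then $|a-\gamma(\tau)|_u\le5s_j$.

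If $a$ had been discarded, it would lie in some $W(z,i)$ with $\delta s_i\ge10s(a)\ge10s_j$. Then $\gamma(\tau)$ would lie in $W^*(z,i)$, which is excluded. Hence $a\in A$ and $\dist(w,A)\le|e|$. So the steps that are $\eps$-close to $A$ have total length at least $7/10$.
\end{proof}

Theorem \ref{T2} follows from Lemma \ref{walls} and Theorem \ref{T1}.

\begin{remark}
The factor $\log n$ in Theorem \ref{T2} cannot be replaced by a constant. Ultrametrics are snowflakes, so $T$-disconnected $K$-doubling spaces embed with constants depending only on $T$ and $K$. A bounded factor would therefore make every doubling subset of Hilbert space embeddable, contrary to \cite{OpenAI}.
\end{remark}

\subsection{Embedding a disconnected set}

\begin{lemma}\label{DP}
Fix $N$ and $L\ge1$, and let $T\ge2$. Let $A$ be a $T$-disconnected space with at most $n$ points, in which the ratio of any two nonzero distances is at most $80n$. If $A$ embeds into $\ell_\infty^N$ with distortion $L$, then an embedding with distortion $5L$ can be found in time $n^{O(1)}\exp(O(T^{2N}\log T))$.
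\end{lemma}

\begin{proof}
We may assume $\diam A=1$. Put $s_j=2^{-j}$, and choose $J=O(\log n)$ so that $s_J$ is less than every nonzero distance. A \emph{$j$-cell} is a maximal subset of $A$ connected by chains with steps at most $s_j$. It has diameter at most $Ts_j$, and distinct $j$-cells are more than $s_j$ apart.

The cells of levels $0,\dots,J$ form a tree, in which we regard cells of different levels as different vertices. The root is $A$ and the leaves are the points. Let $Q_j(a)$ be the $j$-cell containing $a$, and choose a point $z_Q$ in each cell $Q$.

To each $j$-cell $Q$ with $j\ge1$ attach an unknown
\[
w(Q)\in\frac{s_j}{100}\,\mathbb Z^N,\qquad\|w(Q)\|\le3LTs_j,
\]
and put $F(a)=\sum_{j=1}^Jw(Q_j(a))$. Let $h$ be the least integer with $2^h\ge100LT$. For $a\ne a'$, let $j$ be the first level with $Q_j(a)\ne Q_j(a')$, so that $d(a,a')>s_j$. Put
\[
\Delta(a,a')=\sum_{i=j}^{\min(j+h,J)}\big(w(Q_i(a))-w(Q_i(a'))\big).
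\]
For every choice of the unknowns,
\begin{equation}\label{tail}
\|F(a)-F(a')-\Delta(a,a')\|\le6LTs_{j+h}\le0.06\,d(a,a').
\end{equation}
Call $w$ \emph{admissible} if
\begin{equation}\label{adm}
\tfrac12d(a,a')\le\|\Delta(a,a')\|\le2L\,d(a,a')\qquad\text{for all }a\ne a'.
\end{equation}
By \eqref{tail}, an admissible $w$ gives a map $F$ of distortion at most $5L$.

An admissible $w$ exists. Let $f:A\to\ell_\infty^N$ satisfy $d(a,a')\le\|f(a)-f(a')\|\le L\,d(a,a')$. If $Q'$ is the parent of $Q$, let $w(Q)$ be a lattice point nearest to $f(z_Q)-f(z_{Q'})$. The sums telescope, and the rounding errors at levels before $j$ cancel. Hence $F(a)-F(a')$ differs from $f(a)-f(a')$ by at most $0.02\,s_j$. Now \eqref{tail} gives \eqref{adm}.

It remains to find an admissible $w$. The \emph{bag} of a $(j-1)$-cell $Q$ is the set of unknowns of its descendants at levels $j,\dots,j+h$. The constraint \eqref{adm} for $a,a'$ involves only the bag of their last common cell, and we assign it to that cell.

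For the descendants at level $i$, the images under $f$ of the chosen points are $s_i$-separated and lie in a cube of side $2LTs_j$. There are at most $(2LT2^{i-j}+1)^N$ of them. So a bag has $O(T^{2N})$ unknowns, each with $O(T^N)$ possible values, and it has $\exp(O(T^{2N}\log T))$ assignments.

Work from the leaves to the root. Keep an assignment of the bag of $Q$ if it satisfies the constraints assigned to $Q$ and if, for each child of $Q$, it agrees on the common unknowns with some kept assignment for that child. The restrictions of an admissible $w$ are all kept. Conversely, the cells whose bags contain a given unknown form a path in the tree. A kept assignment at the root therefore extends, from the root downward, to an admissible $w$. The tree has $O(n\log n)$ vertices, which gives the stated running time.
\end{proof}

\subsection{The algorithm}
\begin{proof}[Proof of Theorem \ref{T3}]
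Suppose first that $X$ embeds into $\R^N$ with distortion $D$. We carry out four steps.
\begin{enumerate}
\item By semidefinite programming \cite{LLR}, find an embedding of $X$ into Hilbert space with distortion at most $2D$. Its image $X'$ embeds into $\ell_\infty^N$ with distortion $L=2D^2\sqrt N$. In particular, $X'$ is $K$-doubling for a known constant $K=K(N,D)$.
\item For each pair of points of $X'$, compute the gate of Lemma \ref{walls}.
\item Embed each gate into $\ell_\infty^N$ with distortion $5L$, using Lemma \ref{DP} with $T=O(\log n)$.
\item Compute the map $F$ of Section 3 from these gates.
\end{enumerate}
The result is an embedding of $X$ into $\R^{N'}$ with distortion at most $D'$, where $N'$ and $D'$ depend only on $N$ and $D$. Step (3) dominates the running time and gives the stated bound.

For an arbitrary input, run the same steps with the same time limit, and check the distortion of the output directly. If a step fails, the time runs out, or the check fails, then $X$ does not embed into $\R^N$ with distortion $D$.
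\end{proof}

\section{Applications to geodesic spaces}
In a geodesic space it is enough to test gates on curves. Let $\eps\le1$, and suppose that every curve from $x$ to $y$ of length at most $(1+\eps)d(x,y)$ spends length at least $\eps\,d(x,y)$ in a closed set $A$. Then $A$ is an $\eps$-gate. To see this, fill the steps of a chain by geodesics, and note that a step whose geodesic meets $A$ is $\eps$-close to $A$.

We also use the following form of the rising sun lemma. Let $\psi:[0,\ell]\to\R$ be $2$-Lipschitz, and put
\[
E(\psi)=\{\tau:\psi(\tau')\ge\psi(\tau)\text{ for all }\tau'\ge\tau\}.
\]
The last time at which $\psi$ takes any given value in $[\psi(0),\psi(\ell)]$ belongs to this closed set. Hence $E(\psi)$ has measure at least $(\psi(\ell)-\psi(0))/2$.

Recall that $f$ is \emph{weakly $H$-quasisymmetric} if $d(w,a)\le d(w,a')$ implies $|f(w)-f(a)|\le H|f(w)-f(a')|$. Assouad's theorem gives every doubling space such maps into Euclidean space. The next result shows that only a Lipschitz bound is missing. It extends the theorem of Semmes \cite{Semmes93} on deformations of $\R^n$ by $A_1$ weights.

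\begin{corollary}\label{qs}
A doubling geodesic space is embeddable if and only if there are $N$ and $H\ge1$ such that, for all $x\ne y$, some $1$-Lipschitz weakly $H$-quasisymmetric map $f:B(x,2d(x,y))\to\R^N$ satisfies $|f(x)-f(y)|\ge d(x,y)/H$.
\end{corollary}

\begin{proof}
A bi-Lipschitz embedding has these properties after rescaling. Conversely, normalize $d(x,y)=1$ and put
\[
A=\{w\in B(x,2):|f(w)-f(w')|\ge d(w,w')/(128H^3)\text{ for all }w'\in B(x,2)\}.
\]
This set is closed, and $f$ embeds it with distortion $128H^3$.

Let $\gamma$ be a unit speed curve from $x$ to $y$ of length $\ell\le2$. Let $v$ be the unit vector in the direction of $f(y)-f(x)$, and put $\psi(\tau)=\langle f(\gamma(\tau)),v\rangle-\tau/(4H)$. Then $E(\psi)$ has measure at least $1/(4H)$. Take $\tau\in E(\psi)$ with $\tau\le\ell-1/(8H)$, and let $w=\gamma(\tau)$. Given $w'\in B(x,2)$, put $s=d(w,w')/(32H)\le1/(8H)$. Since $d(w,\gamma(\tau+s))\le d(w,w')$,
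\[
H|f(w)-f(w')|\ge|f(w)-f(\gamma(\tau+s))|\ge s/(4H).
\]
Hence $w\in A$. So $A$ is a $1/(8H)$-gate, and Theorem \ref{T1} applies.
\end{proof}

For the Grushin plane, Meyerson \cite{Meyerson} showed that $\Phi(x,y)=(x|x|,y)$ is a quasisymmetric map onto $\R^2$. On the ball of radius $2r$ about $(x_0,y_0)$, its Lipschitz constant is $O(|x_0|+r)$. Moving a distance $r$ straight away from the singular line changes $\Phi$ by at least $r(|x_0|+r)$. By quasisymmetry, any displacement of length $r$ from the center changes $\Phi$ by a comparable amount. Corollary \ref{qs} thus recovers the theorem of \cite{Seo1}.

\begin{corollary}
Let $X$ be a geodesic space in which every ball of radius $r$ has one-dimensional Hausdorff measure at most $Cr$. Then $X$ is embeddable, with dimension and distortion depending only on $C$.
\end{corollary}

\begin{proof}
Write $\mu$ for this measure. A ball of radius $r<\frac12\diam X$ has measure at least $r$, so $X$ is doubling. Let $d(x,y)=1$. For a unit speed curve $\gamma$ from $x$ to $y$ of length at most $2$, put $\psi(\tau)=d(x,\gamma(\tau))-\tau/4$ and $V_\gamma=\gamma(E(\psi))$. The set $E(\psi)$ has measure at least $1/4$, and on it $d(x,\gamma(\tau))$ increases at rate at least $1/4$. Hence $d(x,\cdot)$ embeds $V_\gamma$ into $\R$ with distortion $4$, and $\mu(V_\gamma)\ge1/16$.

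Select sets $V_\gamma$ one after another, as long as the new set adds measure at least $1/32$ to their union $A$. All of them lie in $B(x,2)$, so the selection stops after at most $64C$ choices. Then $\mu(V_\gamma\cap A)\ge1/32$ for every $\gamma$, so $A$ is a $1/32$-gate. It is embeddable with constants depending only on $C$, by Lemma \ref{chart}. Now apply Theorem \ref{T1}.
\end{proof}

The exponent one cannot be increased: for every $Q>1$ there are Ahlfors $Q$-regular geodesic spaces that are not embeddable \cite{Laakso,Cheeger}.

\begin{remark}
Like Seo's criterion, Theorem \ref{T1} refers to embeddable subsets, so it is not a characterization by explicit metric inequalities. Theorem \ref{T3} is what turns it into a test. We do not know whether that test can be made to run in polynomial time, or how small $N'$ can be taken in terms of $N$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, European Congress of Mathematics, EMS, 2005, 3--22.
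\bibitem{Arora} S. Arora, Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems, J. ACM 45 (1998), 753--782.
\bibitem{Assouad} P. Assouad, Plongements lipschitziens dans $\R^n$, Bull. Soc. Math. France 111 (1983), 429--448.
\bibitem{BCIS} M. B\u adoiu, J. Chuzhoy, P. Indyk and A. Sidiropoulos, Embedding ultrametrics into low-dimensional spaces, Proc. 22nd Symposium on Computational Geometry, 2006.
\bibitem{Cheeger} J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, Geom. Funct. Anal. 9 (1999), 428--517.
\bibitem{DS} G. David and S. Semmes, Fractured fractals and broken dreams, Oxford University Press, 1997.
\bibitem{GKL} A. Gupta, R. Krauthgamer and J. R. Lee, Bounded geometries, fractals, and low-distortion embeddings, Proc. 44th FOCS, 2003, 534--543.
\bibitem{Heinonen} J. Heinonen, Lectures on analysis on metric spaces, Springer, 2001.
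\bibitem{Laakso} T. J. Laakso, Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality, Geom. Funct. Anal. 10 (2000), 111--123.
\bibitem{LP} U. Lang and C. Plaut, Bilipschitz embeddings of metric spaces into space forms, Geom. Dedicata 87 (2001), 285--307.
\bibitem{LLR} N. Linial, E. London and Y. Rabinovich, The geometry of graphs and some of its algorithmic applications, Combinatorica 15 (1995), 215--245.
\bibitem{MS} J. Matou\v sek and A. Sidiropoulos, Inapproximability for metric embeddings into $\R^d$, Trans. Amer. Math. Soc. 362 (2010), 6341--6365.
\bibitem{Meyerson} W. Meyerson, The Grushin plane and quasiconformal Jacobians, preprint, 2011.
\bibitem{Naor} A. Naor, Metric dimension reduction: a snapshot of the Ribe program, Proc. ICM 2018; arXiv:1809.02376.
\bibitem{OpenAI} OpenAI, A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding, preprint, September 2026, github.com/openai/math.
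\bibitem{Pansu} P. Pansu, M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un, Ann. of Math. 129 (1989), 1--60.
\bibitem{Romney} M. Romney, Conformal Grushin spaces, arXiv:1510.07591.
\bibitem{Semmes93} S. Semmes, Bi-Lipschitz mappings and strong $A_\infty$ weights, Ann. Acad. Sci. Fenn. Ser. A I Math. 18 (1993), 211--248.
\bibitem{Semmes96} S. Semmes, On the nonexistence of bi-Lipschitz parameterizations and geometric problems about $A_\infty$-weights, Rev. Mat. Iberoamericana 12 (1996), 337--410.
\bibitem{Seo1} J. Seo, Bi-Lipschitz embeddability of the Grushin plane into Euclidean space, arXiv:1011.0365.
\bibitem{Seo2} J. Seo, A characterization of bi-Lipschitz embeddable metric spaces in terms of local bi-Lipschitz embeddability, Math. Res. Lett. 18 (2011), 1179--1202.
\bibitem{Talwar} K. Talwar, Bypassing the embedding: algorithms for low dimensional metrics, Proc. 36th STOC, 2004, 281--290.
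\bibitem{TW} J. T. Tyson and J.-M. Wu, Characterizations of snowflake metric spaces, Ann. Acad. Sci. Fenn. Math. 30 (2005), 313--336.
\bibitem{Zolotov} V. Zolotov, Bi-Lipschitz embeddings of SRA-free spaces into Euclidean spaces, preprint, 2019.
\end{thebibliography}

\end{document}
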